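\documentclass[12pt]{amsart}

\usepackage{amsmath, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The minimal rank Sard conjecture]{On the minimal rank Sard conjecture for analytic distributions.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove the minimal rank Sard conjecture in the real-analytic category. For every $n\ge 7$ we construct a polynomial bracket-generating distribution of corank one on $\R^n$ in which any two points are joined by a smooth singular curve. For $n\ge 9$ the distribution can be taken of step two at every point. It is defined by a primitive of a degenerate closed $2$-form. The monodromy of a linear differential equation drives every leaf of the kernel foliation of this form into the degeneracy locus along a path of finite length. The leaves can be taken of dimension two, which is the least possible. The conjecture also fails for germs and in every corank.
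\end{abstract}

\maketitle

\section{Introduction.}

A distribution $D$ on a connected manifold $M$ is {\bf bracket-generating} if its sections and their iterated Lie brackets span every tangent space. It has {\bf step two} if $D\ne TM$ and $D+[D,D]=TM$ at every point. A curve $\gamma:[0,1]\to M$ of class $H^1$ is {\bf horizontal} if it is tangent to $D$ almost everywhere. The horizontal curves starting at a point $o$ form a Hilbert manifold, on which the {\bf endpoint map} $\mathcal E(\gamma)=\gamma(1)$ is smooth. One always has
\begin{equation}\label{image}
D_{\gamma(1)}\subset \operatorname{Im} d_\gamma\mathcal E\subset T_{\gamma(1)}M .
\end{equation}
The curve is {\bf singular} if the second inclusion is strict. It has {\bf minimal rank} if the first inclusion is an equality.

The Sard conjecture of Zhitomirskii and Montgomery says that, for a bracket-generating distribution, the endpoints of the singular curves starting at $o$ form a set of measure zero (see \cite[Section 10.2]{M} and \cite[Problem III]{A}). The {\bf minimal rank Sard conjecture} (\cite{BPR1}, \cite{BPR2}) is the weaker assertion that this holds for the curves of minimal rank. In corank one the two conjectures coincide.

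The Sard conjecture holds in Carnot groups of step two (\cite{LMOPV}, see also \cite{BNV}), for rank two polarizations of metabelian groups (\cite{LLNPR}) and for generic distributions of corank one (\cite{BPR3}). In dimension $3$ stronger statements are known when the Martinet surface is smooth (\cite{BR}) and when the distribution is analytic (\cite{BFPR}).

In the smooth category the Sard conjecture was recently disproved by A.~Lerario, L.~Rizzi and D.~Tiberio \cite{LRT}. They found a distribution of rank two on $\R^4$ whose endpoint map from the origin has no regular values. It is not analytic, and it needs brackets of length five at the origin. B.~Wang and I.~Zelenko \cite{WZ} then gave an equiregular example, with growth vector $(2,3,5,8,9)$, built from bump functions at infinitely many scales.

These examples leave open the following question:

{\it Does the minimal rank Sard conjecture hold for real-analytic distributions? In particular, does the Sard conjecture hold for real-analytic distributions of corank one?}

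The closest earlier work is that of A.~Belotto da Silva, A.~Parusi\'nski and L.~Rifford (\cite{BPR1}, \cite{BPR2}). They proved that the answer is positive if the foliation carrying the singular curves has a property which they call splittability. Foliations by curves have this property. They also showed that an abstract foliation need not have it.

We show that the answer is negative. There is a polynomial distribution of corank one and step two on $\R^9$ in which any two points are joined by a smooth singular curve. Thus no endpoint map of this distribution has a regular value, although all its nilpotent approximations satisfy the Sard conjecture by \cite{LMOPV}. Without the condition on the step, dimension $7$ is enough (Theorem \ref{main}). The minimal rank conjecture then fails in every corank (Theorem \ref{corank}).

Our construction has a parallel in the local theory of singular symplectic forms. W.~Domitrz \cite{D} showed that such a form with a structurally smooth Martinet hypersurface $\{p=0\}$ is determined by its restriction $\sigma$ to the hypersurface, a kernel and an orientation. His proof brings the form to the shape
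\begin{equation}\label{normal}
d(p\,\alpha)+\sigma
\end{equation}
by discarding terms $d(p^2\eta)$, which cannot be seen at the points of the hypersurface. Our forms have a similar shape, and no theorem of \cite{D} is needed in the proofs. In (\ref{normal}) we let $p$ be a complex variable, we let $\alpha=0$ be a linear differential equation, and we take the real part. The kernel is then a foliation by surfaces, and suitable paths in a leaf divide $p$ by a fixed number of modulus greater than $1$. Next we contract $\{p=0\}$ by a substitution which turns $d(p\,\alpha)$ into one of the invisible terms. The form stays polynomial, and the lengths of the successive paths become summable.

Two other ingredients are classical. One is the description of singular curves by the kernel of a closed $2$-form (\cite{H}, \cite{M}). The other is the use of finitely many expanding holonomy maps that cover a compact set, which is familiar from the theory of holomorphic foliations (see for example \cite{LR}).

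The main theorems are stated in section \ref{statements} and the form is constructed in section \ref{construction}. In section \ref{contraction} we join every point to the degeneracy locus, and in section \ref{exceptional} we finish the proofs. Section \ref{small} recalls why the kernel must have dimension at least two and names the case that we do not decide.

\section{Singular curves of distributions of corank one.}\label{statements}

\subsection{Kernel curves}

Let $\beta$ be a smooth $1$-form on $\R^m$ and let $\omega=d\beta$. On $\R^{m}\times\R$, with last coordinate $z$, consider the distribution
$$
D_\beta=\ker (dz-\beta).
$$
A horizontal curve is determined by its initial point and its projection $\gamma$ to $\R^m$. Along it $z$ increases by $\int_\gamma\beta$. By its length we mean the Euclidean length of $\gamma$.

\begin{defn}
A curve $\gamma:[0,1]\to\R^m$ of class $H^1$ is a {\it kernel curve} if $\dot\gamma\rfloor\omega=0$ almost everywhere.
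\end{defn}

The next lemma is standard.

\begin{lem}\label{kernel}
(a) A horizontal curve of $D_\beta$ is singular if and only if its projection is a kernel curve.

(b) If $\beta$ is polynomial and $\omega\not\equiv0$ then $D_\beta$ is bracket-generating. If $\omega$ vanishes nowhere then $D_\beta$ has step two.
\end{lem}

\begin{proof}
For a variation $\xi$ of the projection $\gamma$ with $\xi(0)=0$, Cartan's formula gives
$$
d\mathcal E(\xi)=\Bigl(\xi(1),\ \beta(\xi(1))+\int_0^1\omega(\xi,\dot\gamma)\,dt\Bigr).
$$
If $\gamma$ is a kernel curve, this vector lies in $D_\beta$. If not, some $\xi$ with $\xi(1)=0$ is mapped to $\partial_z$, and $d\mathcal E$ is onto by (\ref{image}). This proves (a).

The fields $\partial_j+\beta(\partial_j)\partial_z$ span $D_\beta$. Their brackets are $\omega(\partial_j,\partial_l)\partial_z$, and the longer brackets are obtained by taking partial derivatives of these coefficients. A nonzero polynomial has a nonzero derivative of some order at each point. This proves (b).
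\end{proof}

Smooth kernel curves can be reversed and concatenated. To keep a concatenation smooth we first compose each piece with a fixed smooth nondecreasing map of $[0,1]$ onto itself which is constant near $0$ and near $1$. We shall also need infinite concatenations.

\begin{lem}\label{concat}
Let $\gamma_0,\gamma_1,\dots$ be smooth kernel curves with $\gamma_l(1)=\gamma_{l+1}(0)$. Suppose that there are $\delta\in(0,1)$ and constants $C_s$ such that $|\gamma_l^{(s)}|\le C_s\delta^l$ for all $l\ge0$ and $s\ge1$. Then their concatenation, completed by its limit point, can be parametrized as a smooth kernel curve on $[0,1]$.
\end{lem}

\begin{proof}
Reparametrize $\gamma_l$ as above and run it on $[1-\frac1{l+1},1-\frac1{l+2}]$. The $s$-th derivative on this interval is $O((l+2)^{2s}\delta^l)$. So the curve has a limit at $t=1$, and all its derivatives tend to $0$ there.
\end{proof}

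\subsection{The type of $D_\beta$}

Let $\beta$ be analytic and let $2c$ be the maximal rank of $\omega$. The rank equals $2c$ outside the proper analytic subset
$$
\Sigma=\{\omega^c=0\},
$$
which we call the {\it degeneracy locus}. On $\R^m\setminus\Sigma$ the kernel of $\omega$ is tangent to a foliation with leaves of dimension $h=m-2c$. We say that $D_\beta$ has {\it type} $(c,h)$. Singular symplectic forms have $h=0$, and for them $\Sigma$ is the Martinet hypersurface.

\begin{ex}\label{seven}
On $\R^6=\C^3$ with complex coordinates $(r,X,W)$ put
$$
a=\tfrac14-i,\qquad Y=(X+r)W+r^3,
$$
$$
\eta=X(X-r)(r\,dY-2Y\,dr)-\bigl(a(X-r)Y+Xr^2\bigr)(r\,dX-X\,dr),
$$
and $\beta=\re(r^2\eta)$. This is the case $k=0$ of the construction in section \ref{construction}. We shall see that $D_\beta$ has type $(2,2)$ and that any two points of $\R^7$ are joined by a singular curve of $D_\beta$.
\end{ex}

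\subsection{Main theorems.}

\begin{thm}\label{main}
Let $c\ge2$, $h\ge2$ and $n=2c+h+1$. There exists a polynomial $1$-form $\beta$ on $\R^{n-1}$ such that $D_\beta$ is bracket-generating of type $(c,h)$ and has the following properties.

(a) Any two points of $\R^n$ are joined by a singular curve of class $C^\infty$.

(b) For every $\varepsilon>0$ the endpoints of the singular curves of length less than $\varepsilon$ starting at $0$ form a set with nonempty interior.

(c) The rank of $d\beta$ is at least $2c-4$ at every point. In particular $D_\beta$ has step two if $c\ge3$.
\end{thm}

In corank one every singular curve has minimal rank. So (a) disproves the analytic minimal rank Sard conjecture, and by (b) it fails in every neighbourhood of the origin. Higher corank is covered by the next theorem.

\begin{thm}\label{corank}
For every $l\ge1$ there exists a polynomial distribution of corank $l$ and step two on $\R^{9l}$ in which any two points are joined by a smooth horizontal curve of minimal rank.
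\end{thm}

Both theorems follow from Theorem \ref{fibre} and Proposition \ref{shift}. They are proved at the end of section \ref{exceptional}.

\section{A polynomial closed $2$-form with a two-dimensional kernel.}\label{construction}

We begin with a holomorphic model on $\C^3$ with coordinates $(\rho,x,y)$. Put $a=\frac14-i$ and
$$
A=x(x-1),\qquad B=a(x-1)y+x,\qquad \kappa=2x-1+a(x-1),
$$
$$
\alpha=A\,dy-B\,dx,\qquad \theta=\rho\,\alpha .
$$
Then $d\alpha=\kappa\,dx\wedge dy$. Hence along any curve $\gamma(t)=(\rho,x,y)$ with real parameter $t$ we have
\begin{equation}\label{contract}
\dot\gamma\rfloor d\theta=\dot\rho\,\alpha-\alpha(\dot\gamma)\,d\rho+\rho\kappa\,(\dot x\,dy-\dot y\,dx).
\end{equation}

Fix an integer $k\ge0$ and put $N=2k+7$. Our form will be defined on $\C^3\times\R^{2k}$, with complex coordinates $(r,X,W)$ and real coordinates $v=(v_1,\dots,v_{2k})$. Let
$$
\beta_0=\sum_{j=1}^k v_{2j-1}\,dv_{2j},\qquad \sigma=d\beta_0 .
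$$
We also write $v_0=r$. This complex variable is not a component of $v$.

Let $b_j=-1-j$ for $j=0,\dots,2k$. Let $L_j$ be the polynomial of degree $2k$ that equals $1$ at $b_j$ and $0$ at the other $b_l$. Put
$$
\varphi(x)=\prod_{j=0}^{2k}(x-b_j),\qquad \psi(x,r,v)=\sum_{j=0}^{2k}v_jL_j(x).
$$
On $\{r\ne0\}$ we use the coordinates $(r,x,w,v)$, where $x=X/r$ and $w=W/r$. Define $\Phi:\{r\ne0\}\to\C^3$ by
\begin{equation}\label{Phi}
\Phi(r,x,w,v)=(\rho,x,y),\qquad \rho=r^N,\qquad y=\varphi(x)\,w+\psi(x,r,v).
\end{equation}
Finally put
\begin{equation}\label{beta}
\beta=\beta_0+\re\Phi^\ast\theta,\qquad \omega=d\beta=\sigma+\re\Phi^\ast d\theta .
\end{equation}

\begin{prop}\label{form}
(a) The form $\beta$ extends to a polynomial $1$-form on $\C^3\times\R^{2k}$. At every point of $\{r=0\}$ we have $\beta=\beta_0$ and $\omega=\sigma$.

(b) The rank of $\omega$ is at least $2k$ at every point, and $D_\beta$ has type $(k+2,2)$.
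\end{prop}

\begin{proof}
The function $y$ in (\ref{Phi}) has degree $2k+2$ in $(x,w)$. So $Y=r^{2k+2}y$ is a polynomial in $(r,X,W,v)$. Substituting $x=X/r$ and $y=Y/r^{2k+2}$ we find $\Phi^\ast\alpha=r^{-2k-5}\eta$, where
\begin{align*}
\eta={}&X(X-r)\bigl(r\,dY-(2k+2)Y\,dr\bigr)\\
&-\bigl(a(X-r)Y+Xr^{2k+2}\bigr)(r\,dX-X\,dr).
\end{align*}
Thus $\Phi^\ast\theta=r^2\eta$. This form is polynomial, and both it and its differential vanish at the points of $\{r=0\}$. This proves (a).

Fix $(r,X,W)$ with $r\ne0$. The restriction of $\Phi^\ast\theta$ to $\{(r,X,W)\}\times\R^{2k}$ is $\rho A\sum_{j\ge1}L_j(x)\,dv_j$, which has constant coefficients. So $\omega$ restricts to $\sigma$ on this subspace. By (a) the same is true for $r=0$. Hence the rank of $\omega$ is at least $2k$.

On the open set where $r$, $\varphi(x)$ and $A$ are nonzero, the map $(\Phi,v)$ is a local diffeomorphism to $\C^3\times\R^{2k}$. It identifies $\omega$ with the direct sum of $\re d\theta$ and $\sigma$. The holomorphic form $d\theta$ contains the term $A\,d\rho\wedge dy$, so its kernel is a complex line. A complex linear functional with zero real part is zero, so $\re d\theta$ has the same kernel. Therefore $\omega$ has rank $2k+4$ on a dense open set.
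\end{proof}

\section{Kernel curves of finite length that reach the degeneracy locus.}\label{contraction}

In this section and the next one, $\beta$ is the form (\ref{beta}). We call a smooth kernel curve $\gamma$ a {\it null curve} if $v$ is constant along it and $\beta(\dot\gamma)=0$. The horizontal lift of a null curve is singular and changes neither $v$ nor $z$. Let
$$
U=\C\setminus\{0,1,b_0,\dots,b_{2k}\}.
$$

\begin{thm}\label{fibre}
(a) Every point $(r,X,W,v)$ is joined to $(0,0,0,v)$ by a null curve.

(b) Let $R>0$ and let $E$ be the union of a compact subset of $U$ and the set $\{b_0,\dots,b_{2k}\}$. There is a constant $C$ such that, if $r\ne0$, $x\in E$ and $|r|,|w|,|v|\le R$, then this curve can be chosen of length at most $C|r|$.
\end{thm}

We first study the model. Call a curve $\gamma$ in $\C^3$ a {\it characteristic} if
$$
\alpha(\dot\gamma)=0\quad\text{and}\quad\dot\gamma\rfloor d\theta=0 .
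$$
By (\ref{beta}), a smooth curve in $\{r\ne0\}$ with constant $v$ is null whenever its image under $\Phi$ is a characteristic.

Suppose that $A\ne0$ and $\alpha(\dot\gamma)=0$. Then $\dot x\,dy-\dot y\,dx=(\dot x/A)\alpha$, and the right hand side of (\ref{contract}) equals $(\dot\rho+\rho\kappa\dot x/A)\alpha$. So over $\C\setminus\{0,1\}$ the characteristics are the solutions of the linear equations
\begin{equation}\label{ode}
\dot y=\Bigl(\frac{ay}{x}+\frac1{x-1}\Bigr)\dot x,\qquad
\dot\rho=-\Bigl(\frac{a+1}{x}+\frac1{x-1}\Bigr)\rho\,\dot x .
\end{equation}
With a branch of $x^a$ continued along the path, they read
\begin{equation}\label{integrated}
\frac{d}{dt}\bigl(x^{-a}y\bigr)=\frac{x^{-a}\,\dot x}{x-1},\qquad \rho\,x^{a}A=\mathrm{const}.
\end{equation}
Every smooth path $x(t)$ in $\C\setminus\{0,1\}$ is therefore covered by characteristics
\begin{equation}\label{solution}
\rho(t)=e(t)^N\rho(0),\qquad y(t)=f(t)\,y(0)+g(t).
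\end{equation}
Here $e$, $f$, $g$ are smooth functions depending only on the path, $e$ has no zeros and $e(0)=1$. If the path is a loop, we call the map $(\rho(0),y(0))\mapsto(\rho(1),y(1))$ its monodromy.

Put $x_\ast=\frac32$ and
$$
\mu=\exp(2\pi i a)=i\exp(2\pi).
$$
Note that $|\mu|>1$ and that $\mu$ is not real.

\begin{lem}\label{loops}
For every sufficiently large closed disc $K\subset\C$ centred at $0$ there is a finite set $\mathcal L$ of smooth loops in $U$, based at $x_\ast$, with the following property. For each $y\in K$ the monodromy of some loop in $\mathcal L$ sends $(\rho,y)$ to $(\rho/\mu,y')$ with $y'\in K$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{loops}]
The circles $|x|=\frac32$ and $|x-1|=\frac12$ lie in $U$ and pass through $x_\ast$. Let $M_0$ and $M_1$ be their monodromies, for the counterclockwise orientation. Along the first circle $x^a$ is multiplied by $\mu$. So (\ref{integrated}) gives
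$$
M_0(\rho,y)=(\rho/\mu,\ \mu y+\nu)
$$
for some $\nu\in\C$. The principal branch of $x^a$ is holomorphic on the disc $|x-1|\le\frac12$. So (\ref{integrated}) and the residue theorem give
$$
M_1(\rho,y)=(\rho,\ y+\tau),\qquad \tau=2\pi i\,x_\ast^{\,a}\ne0 .
$$
Consequently $M_0M_1M_0^{-1}(\rho,y)=(\rho,y+\mu\tau)$.

Since $\mu$ is not real, $\Lambda=\Z\tau+\Z\mu\tau$ is a lattice in $\C$. For each $\lambda\in\Lambda$ some concatenation of the two circles and their reverses has monodromy
$$
(\rho,y)\mapsto(\rho/\mu,\ \mu y+\nu+\lambda).
$$
Take $K$ so large that $K+\Lambda=\C$. For each $y\in K$ there is $\lambda\in\Lambda$ with $\mu y+\nu+\lambda\in K$. All such $\lambda$ lie in the bounded set $K-\mu K-\nu$, so there are finitely many of them. Let $\mathcal L$ contain one loop for each.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fibre}]
If $r=0$, the segment from $(0,X,W,v)$ to $(0,0,0,v)$ is null by Proposition \ref{form}(a). So let $r\ne0$. We keep $v$ fixed. A smooth characteristic which starts at $\Phi(r,x,w,v)$, and along which $\rho\,\varphi(x)\ne0$, lifts to a null curve starting at $(r,x,w,v)$. Indeed, we continue the root $r(t)$ of $r(t)^N=\rho(t)$ and put
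\begin{equation}\label{lift}
w(t)=\frac{y(t)-\psi(x(t),r(t),v)}{\varphi(x(t))},\qquad X(t)=r(t)x(t),\qquad W(t)=r(t)w(t).
\end{equation}
We distinguish four cases according to the value of $x$.

{\it Case 1: $x=x_\ast$.} Choose $K$ as in Lemma \ref{loops}, containing the initial value of $y$. Applying the lemma repeatedly and lifting, we get consecutive null curves $\gamma_0,\gamma_1,\dots$, each lying over a loop of $\mathcal L$. The values $r_l$, $y_l$ of $r$, $y$ at the initial point of $\gamma_l$ satisfy
$$
y_l\in K,\qquad |r_l|=\delta^l|r|,\qquad\text{where }\ \delta=|\mu|^{-1/N}<1 .
$$
By (\ref{solution}) and (\ref{lift}),
$$
\gamma_l(t)=\bigl(r_l\,e(t)\cdot(1,x(t),w(t)),\ v\bigr),\qquad
w=\frac{f y_l+g-\psi(x,r_le,v)}{\varphi(x)} .
$$
The functions $x,e,f,g$ belong to a finite list, $\varphi(x(t))$ has no zeros, and the sequences $y_l$, $r_l$ are bounded. Hence
$$
|\gamma_l^{(s)}|\le C_s|r|\,\delta^l\qquad (s\ge1),
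$$
with $C_s$ independent of $l$, and the curves $\gamma_l$ converge to the point $(0,0,0,v)$. By Lemma \ref{concat} their concatenation is a null curve ending at this point. Its length is at most $C_1|r|/(1-\delta)$. If $r$, $w$, $v$ range over bounded sets, then one disc $K$ and one constant $C_1$ serve for all of them.

{\it Case 2: $x\in U$.} Join $x$ to $x_\ast$ by a smooth path in $U$, lift it by (\ref{solution}) and (\ref{lift}), and continue as in Case 1. If $x$ ranges over a compact subset of $U$, the paths can be chosen with bounded speed inside a compact subset of $U$. Then $e,f,g$ and their first derivatives are uniformly bounded. So for bounded $r,w,v$ the new piece has length $O(|r|)$, it multiplies $r$ by a bounded factor, and it keeps $w$ bounded.

{\it Case 3: $x=b_j$.} Take the characteristic starting at $\Phi(r,b_j,w,v)=(r^N,b_j,v_j)$ and lying over the path $x(t)=b_j+it$, $0\le t\le1$. In (\ref{lift}) the numerator of $w(t)$ vanishes at $t=0$, and the denominator is $t$ times a smooth function without zeros. So $w(t)$ is smooth on $[0,1]$. We get a null curve from $(r,b_j,w(0),v)$ to a point with $x=b_j+i\in U$.

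The map $\Phi$ is constant on the segment from $(r,b_j,w,v)$ to $(r,b_j,w(0),v)$, so this segment is null too. We follow the segment, then the curve, and then continue as in Case 2. The function $w(t)$ depends affinely on $(r,v)$, with smooth coefficients. So for bounded $r,w,v$ both new pieces have length $O(|r|)$, and $w$ stays bounded. This completes the proof of (b).

{\it Case 4: $x=0$ or $x=1$.} Here $A=0$, so $\alpha(\dot\gamma)=0$ for every curve with constant $x$. For such a curve the right hand side of (\ref{contract}) equals
$$
\bigl(ay\dot\rho+(1+a)\rho\dot y\bigr)dx\ \text{ if }x=0,\qquad
-(\dot\rho+\rho\dot y)\,dx\ \text{ if }x=1 .
$$
Thus the following curves, defined for $t\ge0$, are characteristics:
\begin{align*}
x&=0, & y(t)&=y(0)\exp(-it), & \rho(t)&=\rho(0)\exp\bigl(i(1+1/a)t\bigr),\\
x&=1, & y(t)&=y(0)+t, & \rho(t)&=\rho(0)\exp(-t).
\end{align*}
We have $\re(i/a)=-\frac{16}{17}$. So in both cases $r(t)$ decays exponentially with all its derivatives, while $w(t)$ and its derivatives grow at most linearly. Hence $(r,X,W)$ decays exponentially with all its derivatives. It remains to apply Lemma \ref{concat} to the restrictions of the lift to the intervals $[l,l+1]$.
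\end{proof}

\section{Kernel curves in the exceptional fibres and proofs of the main theorems.}\label{exceptional}

By Theorem \ref{fibre}, any two points with the same $v$ and $z$ are joined by a singular curve. To change $v$ and $z$ we use the sets $\{r\ne0,\ x=b_j\}$, along which $\Phi$ is not a submersion and $\omega$ has additional kernel curves.

For $j=1,\dots,2k$ let $H_j\in\R^{2k}$ be the vector with $H_j\rfloor\sigma=-dv_j$. These vectors form a basis, and $dv_j(H_j)=0$. For $j=0,\dots,2k$ put $A_j=b_j(b_j-1)>0$.

\begin{prop}\label{shift}
Let $v\in\R^{2k}$ and let $s,s'$ be positive numbers. For each $j=0,\dots,2k$ there is a smooth kernel curve $\gamma$ in $\{x=b_j\}$, starting over $v$, along which $r$ is real and moves linearly from $s$ to $s'$, and which has the following property.

(a) If $j\ge1$, then $\gamma$ ends over $v+A_j(s'^N-s^N)H_j$.

(b) If $j=0$, then $v$ is constant along $\gamma$ and
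$$
\int_\gamma\beta=\frac{A_0}{N+1}\bigl(s'^{N+1}-s^{N+1}\bigr).
$$
In both cases $w$ is given along $\gamma$ by an affine function of $(r,v)$ that depends only on $j$.
\end{prop}

\begin{proof}
By (\ref{Phi}), at the points of $\{x=b_j\}$ we have $y=v_j$ and, as covectors on the whole tangent space,
$$
dy=dv_j+u\,dx,\qquad\text{where }\ u=\varphi'(b_j)\,w+\frac{\partial\psi}{\partial x}(b_j,r,v).
$$
Since $\varphi'(b_j)\ne0$, we may prescribe $u$ instead of $w$. At these points $\Phi^\ast\alpha=A_j\,dv_j+(A_ju-B)\,dx$. So for a curve $\gamma$ in $\{x=b_j\}$ we have $\Phi^\ast\alpha(\dot\gamma)=A_j\dot v_j$, and (\ref{contract}) gives
\begin{equation}\label{rail}
\dot\gamma\rfloor\Phi^\ast d\theta=A_j(\dot\rho\,dv_j-\dot v_j\,d\rho)+\bigl(\dot\rho\,(A_ju-B)-\rho\kappa\dot v_j\bigr)dx .
\end{equation}
Let $r(t)=(1-t)s+ts'$.

For $j\ge1$ define $\gamma$ by
$$
v(t)=v+A_j\bigl(r(t)^N-s^N\bigr)H_j,\qquad A_ju=B .
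$$
Then $\dot v_j=0$, and (\ref{rail}) equals the real covector $A_j\dot\rho\,dv_j$. On the other hand $\dot\gamma\rfloor\sigma=-A_j\dot\rho\,dv_j$. By (\ref{beta}) we get $\dot\gamma\rfloor\omega=0$. This proves (a).

For $j=0$ recall that $v_0=r$. Keep $v$ constant and define $\gamma$ by
$$
A_0u=B+\kappa r/N .
$$
Since $\rho=r^N$, we have $\dot\rho\,dr-\dot r\,d\rho=0$ and $\dot\rho\,r/N=\rho\dot r$. So both terms of (\ref{rail}) vanish, and $\gamma$ is a kernel curve. Along it $\beta(\dot\gamma)=A_0r^N\dot r$, which proves (b).

The last assertion holds because $B$ and $\partial\psi/\partial x$ are affine in $(r,v)$ on $\{x=b_j\}$, and $\kappa$ is constant there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
First let $h=2$. Take the form (\ref{beta}) with $k=c-2$. By Proposition \ref{form} and Lemma \ref{kernel}(b), the distribution $D_\beta$ is bracket-generating of type $(c,2)$ and satisfies (c).

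To prove (a), fix two points of $\R^n$. By Theorem \ref{fibre}(a), null curves let us change $(r,X,W)$ at will without changing $v$ or $z$. In particular they take us to the initial point of any curve of Proposition \ref{shift} that starts over the current value of $v$. The differences $s'^N-s^N$ and $s'^{N+1}-s^{N+1}$ take all real values. So the curves with $j=1,\dots,2k$, used once each, bring $v$ to the required value. One curve with $j=0$ then brings $z$ to the required value, and a last null curve does the same for $(r,X,W)$. The concatenation is a smooth kernel curve. By Lemma \ref{kernel}(a) its horizontal lift is singular.

To prove (b), carry out the same procedure from the origin. Use one small number $s$ for all the curves of Proposition \ref{shift}, and take $s'=s_j\in(s/2,2s)$ for the curve with index $j$. The final value of $v$ is
$$
\sum_{j=1}^{2k}A_j(s_j^N-s^N)H_j .
$$
The final value of $z$ is $A_0s_0^{N+1}/(N+1)$ plus a smooth function of $s_1,\dots,s_{2k}$. Hence $(s_0,\dots,s_{2k})\mapsto(v,z)$ is a local diffeomorphism, and its image $O$ is open. Let the last null curve end at an arbitrary point of the open set
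$$
O'=\{0<|r|<s,\ |x-x_\ast|<\tfrac14,\ |w|<1\}\subset\C^3 .
$$
The endpoints then fill $O'\times O$. As $s\to0$, the values of $v$ and $w$ on the curves of Proposition \ref{shift} stay bounded, and these curves have length $O(s)$. By Theorem \ref{fibre}(b) the null curves have length $O(s)$ too. The number of pieces is fixed, so the total length is less than $\varepsilon$ for small $s$.

For $h>2$ pull $\beta$ back to $\C^3\times\R^{2k}\times\R^{h-2}$. Every curve along the last factor is a kernel curve on which $\beta$ vanishes, so all the assertions persist.
\end{proof}

\begin{proof}[Proof of Theorem \ref{corank}]
Let $D$ be the distribution on $\R^9$ given by Theorem \ref{main} for $(c,h)=(3,2)$. The product of $l$ copies of $D$ has corank $l$ and step two. Its endpoint map is the product of the endpoint maps of the factors. Join the given points by a curve whose $l$ components are smooth singular curves of $D$. For each component the first inclusion in (\ref{image}) is an equality. Hence it is an equality for the product.
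\end{proof}

\section{Distributions with a kernel of dimension at most one.}\label{small}

The assumption $h\ge2$ in Theorem \ref{main} cannot be dropped. This is known: the next proposition is a special case of the results of \cite{BPR1} and \cite{BPR2}, and the use of the divergence goes back to \cite{BR}. We include the short proof because it shows what two-dimensional leaves are needed for.

\begin{prop}\label{line}
Let $\beta$ be an analytic $1$-form on $\R^m$ and let $D_\beta$ have type $(c,h)$ with $c\ge1$ and $h\le1$. Then the endpoints of the singular curves starting at any given point form a set of measure zero.
\end{prop}

\begin{proof}
By Lemma \ref{kernel}(a) it is enough to show that the kernel curves starting at a point $o\in\R^m$ end in a set of measure zero. The set $\Sigma$ has measure zero. If $h=0$, kernel curves are locally constant outside $\Sigma$, so they end in $\Sigma\cup\{o\}$.

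Let $h=1$ and let $\Omega$ be the standard volume form. Define a vector field $V$ by $V\rfloor\Omega=\omega^c$. It vanishes exactly on $\Sigma$ and spans the kernel of $\omega$ elsewhere. It preserves $\Omega$, because $\omega^c$ is closed. A kernel curve stays in one orbit of $V$ as long as it avoids $\Sigma$. Suppose that it ends outside $\Sigma$ and outside the orbit of $o$. Then it meets $\Sigma$, and its part after the last meeting lies in an orbit that converges to a point of $\Sigma$ in one direction of time.

Let $S_R$ be the set of points whose forward orbit stays in the closed ball of radius $R$ and converges to a point of $\Sigma$. This Borel set has finite measure, and the time one map of $V$ sends it injectively into itself. By the Poincar\'e recurrence theorem almost every point of $S_R$ is recurrent. A recurrent point of $S_R$ equals the limit of its orbit, so it lies in $\Sigma$. Thus $S_R$ has measure zero for every $R$. The same argument applies to $-V$.
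\end{proof}

\begin{rem}
The monodromy maps of Lemma \ref{loops} also preserve volume, since they preserve $d\rho\wedge dy$. But the loop is chosen according to the point. The resulting map of $\C\times K$ into itself is not injective, and this is why it can contract $\rho$ everywhere. By the theorem of \cite{BPR1} and \cite{BPR2} recalled in the introduction, our distributions do not satisfy the splittability assumption.
\end{rem}

\begin{rem}
Theorem \ref{main} and Proposition \ref{line} decide, for every type $(c,h)$ with $c\ge2$, whether all analytic distributions $D_\beta$ of that type satisfy the Sard conjecture. They do if and only if $h\le1$. We do not know the answer for $c=1$ and $h\ge2$. For this reason we do not know whether an analytic counterexample of corank one exists in dimension $5$ or $6$.
\end{rem}

\end{document}
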